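\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\HB}{H^{Bog}}
\newcommand{\EB}{E^{Bog}}

\begin{document}
\title{Fully connected spin systems. A polynomial time construction of the ground state under a spectral gap condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $n$ quantum spins with all-to-all two-body couplings of mean field size. We assume a gap $\Delta$ above a nondegenerate ground state, and no symmetry, sign condition or weak coupling. We give a deterministic classical algorithm that computes the ground state energy with additive error $\varepsilon$, and a description of the ground state vector, in time $e^{C\Delta^{-9}}(n/\varepsilon)^C$. This holds for $\Delta\ge n^{-\beta}$ and $\varepsilon\ge e^{-n^\beta}$, where $\beta>0$ is an absolute constant. Thus the local Hamiltonian problem for these systems is in $\mathsf P$ if the gap is constant. For a gap $n^{-\beta}$ we show that it is $\mathsf{NP}$-complete under randomized reductions. The proof derives Bogoliubov theory from the gap alone, and then applies a Feshbach flow in the occupation numbers in which every step gains a power of $n$.
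\end{abstract}

\noindent{\bf Summary of contents}
\begin{itemize}
\item Section \ref{model} defines the model, discusses earlier work, and relates the spin Hamiltonian to a Bogoliubov Hamiltonian.
\item Section \ref{review} collects the known tools that we use.
\item Section \ref{outline} describes the algorithm and its Feshbach flow.
\item Section \ref{rigorous} proves that the algorithm is correct. The main result is Theorem \ref{main}.
\item Section \ref{appendix} contains the estimates on Fock space and the hardness result.
\end{itemize}

\section{Spins with all-to-all interactions}\label{model}

We study the cost of computing the ground state of $n$ spins of dimension $q$, when each spin may interact with all the others. The couplings are of mean field size and are otherwise arbitrary. In particular there is no permutation symmetry to reduce the dimension $q^n$ of the problem.

For general two-body Hamiltonians, computing the ground state energy with error $1/\mathrm{poly}(n)$ is $\mathsf{QMA}$-complete \cite{KKR}. This remains true for couplings of mean field size, because any instance can be divided by a power of $n$. A basic question is when a spectral gap makes the problem easy. For short range chains it does, by the area law of Hastings \cite{Ha} and the algorithm of Landau, Vazirani and Vidick \cite{LVV}. Weakly coupled spins on graphs of bounded degree are treated in \cite{BDL}. For chains with couplings decaying faster than $r^{-2}$, Kuwahara and Saito \cite{KS} proved an area law and raised the algorithmic question.

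For fully connected systems there are two lines of results. The first uses product states and needs no gap \cite{GK,BH,Be}. It gives polynomial time algorithms whose error, in our normalization, is a small constant times $n$. The recent subexponential algorithm of \cite{CA} for general 3-local Hamiltonians also has an extensive error. Such errors are far larger than the gap and do not identify the ground state.

The second line assumes a gap, and is the closest to this paper. Kim and Kuwahara \cite{KK1} proved a polylogarithmic bound on the entanglement entropy, and deduced that a matrix product approximation with error $1/\mathrm{poly}(n)$ exists. Entanglement in such systems is studied further in \cite{KK2,KK3}. To our knowledge it has remained open whether the ground state, or even its energy up to an error of order one, can be computed in polynomial time.

We answer this question for the following class.

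\begin{definition}\label{class}
We consider Hamiltonians
\[
H=\sum_{i=1}^n h_i+\sum_{i<j}h_{ij}
\]
on $(\mathbb C^q)^{\otimes n}$, where $h_i$ and $h_{ij}=h_{ji}$ are Hermitian and act on the sites indicated, subject to two conditions.
\begin{enumerate}
\item (\underline{Mean field size}) For every $i$, $\|h_i\|\le1$ and $\sum_{j\ne i}\|h_{ij}\|^2\le 1/n$.
\item (\underline{Gap}) The lowest eigenvalue $E_0$ is simple, with normalized eigenvector $\Psi$. All other eigenvalues are at least $E_0+\Delta$, where $\Delta\in(0,1]$ is given.
\end{enumerate}
\end{definition}

Condition 1 holds if $\|h_{ij}\|\le1/n$. After multiplying $H$ by a constant, it also holds for Kac normalized power laws $\|h_{ij}\|\le L^{\alpha-d}|i-j|^{-\alpha}$ on $\{1,\dots,L\}^d$ with $0\le\alpha<d/2$. It implies
\begin{equation}\label{sums}
\sum_j\|h_{ij}\|\le1,\qquad \sum_{i,j}\|h_{ij}\|^2\le1,\qquad \|h_{ij}\|\le n^{-1/2}.
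\end{equation}

For fixed $q$ and $\Delta$ we compute $E_0$, a description of $\Psi$, and all two-site marginals of $\Psi$, with error $1/\mathrm{poly}(n)$ and in polynomial time. The energy problem stays in $\mathsf{NP}$ when the gap is as small as $n^{-\beta}$, and there it is $\mathsf{NP}$-hard under randomized reductions.

The method comes from Pizzo's construction of the ground state of a Bose gas in a box \cite{Pi}. He discards the sector of large occupation numbers, and outside that sector the cubic and quartic terms of the Hamiltonian are small. He then removes the remaining sectors one at a time with the Feshbach map, until a scalar fixed point equation is left. The scheme rests on the short range of the interaction in the occupation numbers. For us this property reads:

\emph{One application of the Hamiltonian changes the number of excited spins by at most two, and the number of Bogoliubov quasi-particles by at most six.}

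We run the flow in the number of quasi-particles. Each step then gains a power of $n$, so a bounded number of steps gives any inverse polynomial precision.

Three difficulties are absent for the Bose gas. First, the condensate is an unknown product state, and the mean field energy can have many local minima. Second, the stability of the condensate must be deduced from the gap. In work on Bose gases it is assumed, or follows from a sign condition on the potential \cite{Se,LNSS,BPS}. Third, spin excitations obey a hard core constraint.

We also use several known ideas. The control of fluctuations by the gap appears in \cite{KAAV}, and it underlies the mean field approximation in \cite{KK1}. The hard core is handled by Dyson's non-self-adjoint boson representation \cite{Dy}. The search for the condensate uses low rank approximation, as in \cite{FK}. Expansions to all orders around Bogoliubov theory were obtained for bosons in \cite{BPS}.

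\subsection{The Hamiltonian in a frame and its Bogoliubov part}

A \emph{frame} is a choice of an orthonormal basis $|0\rangle_i,\dots,|q-1\rangle_i$ at each site. Let $p_i$ project onto $|0\rangle_i$, and let $\Omega=\bigotimes_i|0\rangle_i$. A \emph{mode} is a pair $x=(i,a)$ with $1\le a\le q-1$. We set
\[
\sigma^+_{ia}=|a\rangle\langle0|_i,\qquad \sigma^-_{ia}=|0\rangle\langle a|_i,\qquad \tau_{i,aa'}=\sigma^+_{ia}\sigma^-_{ia'},\qquad N=\sum_i(1-p_i).
\]
The identity and the operators $\sigma^\pm,\tau$ form a basis of the operators at site $i$. Expanding in this basis gives
\begin{equation}\label{expand}
H=e+\sum_x(f_x\sigma_x^++h.c.)+\sum_{x,y}A_{xy}\sigma^+_x\sigma^-_y+\frac12\sum_{x,y}(B_{xy}\sigma_x^+\sigma_y^++h.c.)+H_3+H_4 .
\end{equation}
Here $e=\langle\Omega,H\Omega\rangle$ and $A=A^0+A^1$. With the mean field operator $g_i=h_i+\sum_j\tr_j(h_{ij}p_j)$, the nonzero coefficients are
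\begin{align*}
f_{ia}&=\langle a|g_i|0\rangle, & A^0_{ia,ia'}&=\langle a|g_i|a'\rangle-\delta_{aa'}\langle0|g_i|0\rangle,\\
B_{ia,ja'}&=\langle a,a'|h_{ij}|0,0\rangle, & A^1_{ia,ja'}&=\langle a,0|h_{ij}|0,a'\rangle\qquad(i\ne j).
\end{align*}
The operators $H_3$ and $H_4$ collect the terms $\tau_i\sigma_j^\pm$ and $\tau_i\tau_j$ with $i\neq j$. Their coefficients are bounded by $C\|h_{ij}\|$. Define
\[
\cA=\begin{pmatrix}A&B\\ \bar B&\bar A\end{pmatrix},\qquad Q(u)=\langle u,Au\rangle+\re\sum_{x,y}B_{xy}\bar u_x\bar u_y .
\]
Then $\cA\ge\kappa$ if and only if $Q(u)\ge\kappa|u|^2$ for all $u$. By \eqref{sums}, $\|\cA\|\le C$ and $\|B\|_{HS}\le C$. The norm $|f|$ and the spectrum of $\cA$ depend only on the projections $p_i$.

Let $\cE(u)$ be the energy of the normalized product state with factors proportional to $|0\rangle_i+\sum_au_{ia}|a\rangle_i$. From \eqref{expand},
\begin{equation}\label{taylor}
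\cE(u)=e+2\re\langle u,f\rangle+Q(u)+\mathcal O(|u|^3).
\end{equation}

Let $\cF$ be the bosonic Fock space over the modes, with annihilation operators $b_x$. Put $N_i=\sum_ab^*_{ia}b_{ia}$, and write $N=\sum_iN_i$ on $\cF$ as well. The map $\iota$ that sends a configuration of excited spins to the corresponding occupation number vector is an isometry onto the subspace where all $N_i\le1$. Let $\pi=\iota^*$. Evaluating on spin configurations, one finds
\[
\sigma^+_{ia}\pi=\pi b^*_{ia},\qquad \tau_{i,aa'}\pi=\pi b^*_{ia}b_{ia'},\qquad \sigma^-_{ia}\pi=\pi(1-N_i)b_{ia}.
\]
We substitute these rules in \eqref{expand}, using the second one for the terms with $A^0$. The result is the exact identity
\begin{equation}\label{dyson}
H\pi=\pi\,(e+\HB+W),
\end{equation}
where
\[
\HB=\sum_{x,y}A_{xy}b_x^*b_y+\frac12\sum_{x,y}(B_{xy}b^*_xb^*_y+h.c.).
\]
The operator $W$ consists of the images of $H_3$, $H_4$ and the terms with $f$, and of all corrections containing $N_ib_{ia}$. It is a polynomial of degree at most six in $b,b^*$. It is not self-adjoint.

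\medskip
\noindent{\bf Notation}
\begin{enumerate}
\item $C$ denotes constants depending only on $q$. The letter $M$ denotes quantities $C\Delta^{-p}$ with $p$ an absolute constant. Both may change from line to line.
\item We assume $\Delta\ge n^{-\beta}$ and $n\ge n_0(q)$. The absolute constant $\beta<1/100$ is so small, and $n_0$ so large, that each of the finitely many quantities $M$ below is at most $n^{1/100}$. Smaller systems can be diagonalized directly.
\item $\langle O\rangle=\langle\Psi,O\Psi\rangle$ and $\Var O=\|O\Psi\|^2-|\langle O\rangle|^2$. The marginal of $\Psi$ at site $i$ is $\rho_i$.
\item $|u|$ is the Euclidean norm, and $u_i$ is the part of $u$ belonging to site $i$.
\item We fix a Hermitian basis $T^\mu$ of the $q\times q$ matrices with $\|T^\mu\|\le1$, and write $h_{ij}=\sum_{\mu,\nu}J_{i\mu,j\nu}T_i^\mu T_j^\nu$. The real symmetric matrix $J$ has $\|J\|_{HS}\le C$, and its rows have norm at most $Cn^{-1/2}$.
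\item $\kappa=\kappa_0\Delta^2$, where $\kappa_0(q)\in(0,1]$ is fixed in Proposition \ref{natural}.
\end{enumerate}

\section{Gap inequality and quadratic Hamiltonians: Review of results}\label{review}
The results of this section are known. We include the short proofs because the dependence on $\Delta$ matters.

\subsection{Fluctuations in a gapped ground state}
For every operator $O$, the gap gives
\begin{equation}\label{gap}
\Delta\Var O\le\langle O\Psi,(H-E_0)O\Psi\rangle=\langle O^*[H,O]\rangle .
\end{equation}
If $O$ is Hermitian, the right side equals $\frac12\langle[O,[H,O]]\rangle$. Let $F=\sum_jF_j$ be a sum of Hermitian one-site operators. A term $h_Z$ of $H$, acting on a set $Z$ of one or two sites, satisfies
\begin{equation}\label{double}
\|[F,[h_Z,F]]\|\le8\|h_Z\|\sum_{j\in Z}\|F_j\|^2 .
\end{equation}
Together with \eqref{sums}, this yields (compare \cite{KAAV})
\begin{equation}\label{variance}
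\Var F\le C\Delta^{-1}\sum_j\|F_j\|^2 .
\end{equation}

\subsection{Diagonalization of $\HB$}
The construction below is due to Colpa \cite{Co}. For bounds of this type in infinite dimensions see \cite{NNS}.

\begin{lemma}\label{bog}
If $\cA\ge\kappa$, there are canonical annihilation operators $c_x$, with $b=Uc+Vc^*$, such that
\[
\HB=\EB+\sum_x\omega_xc_x^*c_x,\qquad \kappa\le\omega_x\le C,\qquad \|U\|+\|V\|_{HS}\le M .
\]
\end{lemma}

\begin{proof}
Let $\mathcal S=\mathrm{diag}(1,-1)$ and $\mathcal K=\cA^{1/2}\mathcal S\cA^{1/2}$. The eigenvalues of $\mathcal K$ have modulus between $\kappa$ and $C$. The conjugation $(u,v)\mapsto(\bar v,\bar u)$ commutes with $\cA$ and anticommutes with $\mathcal K$. Hence there is a unitary $\mathcal U$, commuting with this conjugation, such that $\mathcal U^*\mathcal K\mathcal U=\mathrm{diag}(\omega,-\omega)$ with $\omega>0$. Put
\[
\mathcal V=\cA^{-1/2}\,\mathcal U\,\mathrm{diag}(\omega,\omega)^{1/2}=\begin{pmatrix}U&V\\ \bar V&\bar U\end{pmatrix}.
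\]
Then $\mathcal V^*\mathcal S\mathcal V=\mathcal S$, $\mathcal V^*\cA\mathcal V=\mathrm{diag}(\omega,\omega)$ and $\|\mathcal V\|^2\le C/\kappa$. This gives the diagonalization, with $\EB=\frac12(\sum_x\omega_x-\tr A)$.

To bound $\|V\|_{HS}$, put $A'=A-\kappa/2$. Since $\cA-\kappa/2>0$, we have $B(\bar A')^{-1}\bar B\le A'$. Normal ordering the inequality $\sum_xd_x^*d_x\ge0$ for $d=A'^{1/2}b+A'^{-1/2}Bb^*$ therefore gives
\[
\HB\ge\frac\kappa2N-\frac1\kappa\|B\|_{HS}^2 .
\]
Let $\chi_0$ be the vacuum of the $c_x$. Testing $\HB$ on the vacuum of the $b_x$ shows $\EB\le0$. Hence $\|V\|_{HS}^2=\langle\chi_0,N\chi_0\rangle\le2\kappa^{-2}\|B\|^2_{HS}$.
\end{proof}

From now on $\chi_0$ is this normalized Gaussian vector, and $\cN=\sum_xc_x^*c_x$ is the number of quasi-particles.

\section{Ground state of $H$: Outline of the algorithm}\label{outline}

\begin{definition}
A frame is \emph{admissible} if $|f|\le n^{-1/3}$ and $\cA\ge\kappa$.
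\end{definition}

The algorithm has three stages.
\begin{enumerate}
\item It generates a list of at most $e^{C\Delta^{-9}}$ product states from the large eigenvalues of $J$.
\item It improves each of them by a constrained gradient descent on $\cE$. It keeps the resulting frames that are admissible.
\item For each admissible frame it runs the Feshbach flow below, which produces a number $\lambda$ and a vector $\chi\in\cF$. It returns the smallest $\lambda$, with its frame and its vector.
\end{enumerate}

We never have to recognize the correct frame. Every admissible frame gives a number close to \emph{some} eigenvalue of $H$, and at least one frame on the list gives a number close to $E_0$.

\subsection{The Feshbach flow associated with an admissible frame}

Let $P_0$ project onto $\chi_0$. For $j\ge1$ let $P_j$ project onto the \emph{shell} $6(j-1)<\cN\le6j$. Write $W_{jk}=P_jWP_k$ and $K=\HB-\EB$. The operator $K$ preserves each shell, vanishes on $\chi_0$, and is at least $\kappa$ on the other shells. Since $W$ has degree at most six in $c,c^*$,
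\begin{equation}\label{short}
W_{jk}=0\qquad\text{if }|j-k|\ge2 .
\end{equation}

Fix $R\ge1$ and discard all shells above $R$. We remove the shells $R,R-1,\dots,1$ in turn by the Feshbach map, that is, by taking Schur complements of $K+W-z$. By \eqref{short}, removing a shell changes only the diagonal block of the next one. The flow is therefore the recursion
\begin{equation}\label{flow}
G_{R+1}(z)=0,\qquad G_j(z)=\big(K+W_{jj}-z-W_{j,j+1}G_{j+1}(z)W_{j+1,j}\big)^{-1}\quad\text{on }P_j\cF .
\end{equation}
On the last, one-dimensional, shell it leaves the number $\varphi(z)-z$, where
\[
\varphi(z)=\langle\chi_0,(W_{00}-W_{01}G_1(z)W_{10})\chi_0\rangle .
\]
The associated vector is
\begin{equation}\label{vector}
\chi=\sum_{j=0}^R\chi_j,\qquad \chi_j=-G_j(z)W_{j,j-1}\chi_{j-1}\quad(1\le j\le R).
\end{equation}

\begin{lemma}\label{formal}
If the inverses in \eqref{flow} exist, then
\[
(H-e-\EB-z)\pi\chi=\pi\big[(\varphi(z)-z)\chi_0+W_{R+1,R}\chi_R\big].
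\]
\end{lemma}

\begin{proof}
By \eqref{dyson} it suffices to compute $(K+W-z)\chi$. By \eqref{short} and \eqref{vector}, its component in shell $j$, for $1\le j\le R$, is $G_j^{-1}\chi_j+W_{j,j-1}\chi_{j-1}=0$. Its components in the shells $0$ and $R+1$ are the two displayed terms. There are no others.
\end{proof}

\section{Rigorous construction of the ground state}\label{rigorous}

\subsection{Condensation and stability follow from the gap}

Let $m_{j\nu}=\langle T_j^\nu\rangle$ and $v^*=Jm$. The true mean field operator at site $i$ is
\[
\gamma_i=h_i+\sum_\mu v^*_{i\mu}T_i^\mu=h_i+\sum_j\tr_j(h_{ij}\rho_j).
\]
The \emph{natural frame} consists of eigenbases of the $\gamma_i$, ordered by increasing eigenvalue. We denote its projections by $p_i^*$.

\begin{proposition}\label{natural}
For a suitable $\kappa_0(q)>0$, the natural frame has the following properties.
\begin{enumerate}
\item Each $\gamma_i$ has a gap of at least $\Delta/2$ above its lowest eigenvalue, and $\|\rho_i-p_i^*\|\le M/n$.
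\item $|f|\le Mn^{-1/2}$.
\item $\cA\ge4\kappa$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Property 1.} Fix $i$. Up to terms that do not act on site $i$,
\[
H=\gamma_i+\sum_\mu T_i^\mu F^\mu,\qquad F^\mu=\sum_{j\ne i,\,\nu}J_{i\mu,j\nu}(T_j^\nu-m_{j\nu}).
\]
Since $\langle F^\mu\rangle=0$, \eqref{variance} gives $\|F^\mu\Psi\|\le C\eta$, where $\eta=(n\Delta)^{-1/2}$. Let $\epsilon_a\ge0$ be the excitation energies of $\gamma_i$. Then
\begin{equation}\label{motion}
[H,\sigma^\pm_{ia}]\Psi=\pm\epsilon_a\sigma_{ia}^\pm\Psi+r_a^\pm,\qquad r_a^\pm=\sum_\mu[T_i^\mu,\sigma^\pm_{ia}]F^\mu\Psi,\qquad\|r_a^\pm\|\le C\eta .
\end{equation}
Put $w_a=\langle a|\rho_i|a\rangle$ for $0\le a\le q-1$. Note that $|\langle\sigma^\pm_{ia}\rangle|^2\le w_aw_0$.

Inequality \eqref{gap} with $O=\sigma^-_{ia}$ gives $\Delta w_a(1-w_0)\le C\eta$. Summing over $a\geq 1$, we get $\Delta(1-w_0)^2\le C\eta$, so $w_0\ge3/4$. The same inequality with $O=\sigma^+_{ia}$ gives
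\[
\Delta w_0(1-w_a)\le\epsilon_aw_0+C\eta .
\]
Hence $\epsilon_a\ge\Delta/2$.

Now \eqref{motion} reads $(H-E_0+\epsilon_a)\sigma^-_{ia}\Psi=r_a^-$. Since $H\ge E_0$,
\begin{equation}\label{depletion}
\|\sigma^-_{ia}\Psi\|\le C\eta/\Delta .
\end{equation}
Taking the scalar product of the same equation with $\Psi$ gives
\[
\epsilon_a\langle\sigma_{ia}^-\rangle=\sum_\mu\langle[T_i^\mu,\sigma^-_{ia}]F^\mu\rangle .
\]
Expand each commutator in the basis $1,\sigma^\pm,\tau$. The identity contributes zero. Every other term is at most $C\|\sigma^-_{ia'}\Psi\|\,\|F^\mu\Psi\|$ for some $a'$, because $F^\mu$ commutes with the operators at site $i$. Thus $|\langle\sigma^-_{ia}\rangle|\le C\eta^2/\Delta^2$. By \eqref{depletion}, $\langle\tau_{i,aa'}\rangle$ obeys the same bound. Hence $\|\rho_i-p_i^*\|\le C/(n\Delta^3)$.

\emph{Property 2.} We have $f_{ia}=\langle a|g_i-\gamma_i|0\rangle$, and $\|g_i-\gamma_i\|\le M/n$ by Property 1 and \eqref{sums}.

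\emph{Property 3.} Let $S(u)=\mathrm i\sum_x(\bar u_x\sigma_x^--u_x\sigma_x^+)$. The product state $e^{\mathrm itS(u)}\Omega$ has coordinates $tu+\mathcal O(t^3)$ in \eqref{taylor}. Comparing second derivatives at $t=0$ gives
\[
Q(u)=\tfrac12\langle\Omega,[S(u),[H,S(u)]]\Omega\rangle .
\]
By Property 1, the marginals of $\Psi$ and $\Omega$ on any two sites differ by at most $Mn^{-1/2}$ in trace norm. So \eqref{double} and \eqref{gap} give
\[
Q(u)\ge\Delta\Var S(u)-Mn^{-1/2}|u|^2 .
\]
The commutator $[S(u),S(\mathrm iu)]$ is a sum of one-site operators of norm at most $C|u_i|^2$. Its expectation in $\Omega$ is $2\mathrm i|u|^2$. Its expectation in $\Psi$ therefore has modulus at least $|u|^2$. By the uncertainty relation,
\[
\Var S(u)\,\Var S(\mathrm iu)\ge|u|^4/4 .
\]
Since $\Var S(\mathrm iu)\le C|u|^2/\Delta$ by \eqref{variance}, we get $\Var S(u)\ge\Delta|u|^2/C$. This proves $Q(u)\ge4\kappa_0\Delta^2|u|^2$ for a suitable $\kappa_0$.
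\end{proof}

\subsection{The search for the frame}

We first record how $f$ and $\cA$ depend on the frame. If $\delta_i=\|p_i-p_i'\|$, the two bases at site $i$ can be chosen to differ by at most $C\delta_i$. The entries of $A^1$ and $B$ then change by at most $C\|h_{ij}\|(\delta_i+\delta_j)$. Those of $A^0$ and $f$ change by at most $C(\delta_i+\sum_j\|h_{ij}\|\delta_j)$. By \eqref{sums} and the Schur test,
\begin{equation}\label{lipschitz}
\|\cA-\cA'\|\le C\max_i\delta_i,\qquad |f-f'|\le C\Big(\sum_i\delta_i^2\Big)^{1/2}.
\end{equation}

\begin{proposition}\label{search}
In time $e^{C\Delta^{-9}}n^C$ one can compute a list of frames, at least one of which satisfies
\begin{equation}\label{good}
|f|\le\tfrac12n^{-1/3},\qquad\cA\ge2\kappa,\qquad\langle N\rangle\le M .
\end{equation}
\end{proposition}

\begin{proof}
Let $\varrho=\varrho_0\kappa$, where the small constant $\varrho_0(q)$ is fixed in Step 2.

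\emph{Step 1: a product state within $\varrho$ of $p_i^*$ at every site.} For a real vector $v=(v_{i\mu})$, let $p_i(v)$ project onto any lowest eigenvector of $h_i+\sum_\mu v_{i\mu}T_i^\mu$. Put $m(v)_{i\mu}=\tr(p_i(v)T^\mu)$. With $s=\|p_i(v)-p_i^*\|$, the gap of $\gamma_i$ and the minimality of $p_i(v)$ give
\[
\tfrac12\Delta s^2\le\tr\big(\gamma_i(p_i(v)-p_i^*)\big)\le Cs\,|v_i-v_i^*| .
\]
Hence, for all $v$,
\begin{equation}\label{onesite}
\|p_i(v)-p_i^*\|\le C\Delta^{-1}|v_i-v^*_i| .
\end{equation}

Let $0<t<1/2$, and let $\Pi$ project onto the eigenvectors of $J$ whose eigenvalues have modulus larger than $t$. Its rank $r$ is at most $Ct^{-2}$. Since $v^*=Jm$ and $|m|\le q\sqrt n$,
\[
|v^*-\Pi v^*|\le Ct\sqrt n,\qquad|\Pi v^*|\le C\sqrt n .
\]
Take a cubic grid of mesh $t\sqrt{n/r}$ in the range of $\Pi$, with coordinates bounded by $C\sqrt n$. (If $r=0$, take only the origin.) It has at most $\exp(Ct^{-2}\log(1/t))$ points. One of them, $v'$, satisfies $|v'-v^*|\le Ct\sqrt n$.

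By \eqref{onesite} and Proposition \ref{natural},
\[
|m(v')-m|\le Ct\Delta^{-1}\sqrt n+Mn^{-1/2}.
\]
Put $v''=Jm(v')$. The rows of $J$ have norm at most $Cn^{-1/2}$, so $\max_i|v_i''-v_i^*|\le Ct\Delta^{-1}+M/n$. Using \eqref{onesite} again,
\[
\max_i\|p_i(v'')-p_i^*\|\le Ct\Delta^{-2}+M/n .
\]
This is at most $\varrho$ if $t$ is a small constant times $\Delta^4$. We list the product states $(p_i(Jm(v')))_i$ for all grid points $v'$. There are at most $e^{C\Delta^{-9}}$ of them.

\emph{Step 2: descent.} Complete each listed product state to a frame, and consider its function $\cE$ on the convex set $\mathcal D=\{u:\max_i|u_i|\le2\varrho\}$. The diagonal blocks of the Hessian of $\cE$ vary by at most $C\varrho$ on $\mathcal D$. The other blocks vary by at most $C\varrho\|h_{ij}\|$. So the Hessian is within $C\varrho$ of $2Q$ in operator norm, and it is bounded by a constant $L$.

Starting from $u=0$, apply $C\kappa^{-1}\log n$ times the map
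\[
u\mapsto\mathrm{Proj}_{\mathcal D}\big(u-L^{-1}\nabla\cE(u)\big).
\]
Complete the final product state to a frame and put it on the output list.

Now consider the product state singled out in Step 1. By \eqref{lipschitz} and Proposition \ref{natural}, its form $Q$ is at least $4\kappa-C\varrho$. For $\varrho_0$ small, the Hessian is therefore at least $\kappa$ on $\mathcal D$. The map above is then a contraction with factor $1-\kappa/L$. Its fixed point is the minimizer $u^\circ$ of $\cE$ on $\mathcal D$, and the iteration ends within $1/n$ of $u^\circ$.

The product state $(p_i^*)_i$ has coordinates $u^*\in\mathcal D$. By Property 2 of Proposition \ref{natural}, $|\nabla\cE(u^*)|\le Mn^{-1/2}$. Convexity and the minimality of $u^\circ$ give
\[
\kappa|u^*-u^\circ|^2\le\langle\nabla\cE(u^*)-\nabla\cE(u^\circ),u^*-u^\circ\rangle\le Mn^{-1/2}|u^*-u^\circ| .
\]
The output frame thus satisfies $\sum_i\|p_i-p_i^*\|^2\le M/n$. The first two bounds in \eqref{good} follow from \eqref{lipschitz}. The third follows from
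\[
1-\tr(\rho_ip_i)\le\|\rho_i-p_i^*\|+\|p_i-p_i^*\|^2 .\qedhere
\]
\end{proof}

\subsection{Control of the Feshbach flow}

The next proposition does not use the gap of $H$. It applies to every admissible frame, including those of metastable states.

\begin{proposition}\label{control}
Given an admissible frame and $e^{-2n^\beta}\le\varepsilon\le1$, one can compute in time $(n/\varepsilon)^C$ a real number $\lambda$ and a vector $\chi$ of the form \eqref{vector} such that
\[
\|\pi\chi\|\ge\tfrac12,\qquad\|(H-\lambda)\pi\chi\|\le\varepsilon\|\pi\chi\|,\qquad|\lambda-e-\EB|\le\Delta/16 .
\]
In particular, $\lambda$ is within $\varepsilon$ of an eigenvalue of $H$.
\end{proposition}

\begin{proof}
Take $R=\lceil4\log(4/\varepsilon)/\log n\rceil$, so that $R+1\le n^{1/100}$. By Lemmas \ref{W} and \ref{gauss}, for $j\le R$,
\[
\|WP_j\|\le\theta:=M(R+1)^3n^{-1/3}.
\]
By our conventions, $\theta\le\kappa/32$ and $2\theta/\kappa\le n^{-1/4}$.

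Let $|z|\le\kappa/4$. We show by descending induction that $G_j(z)$ exists and has norm at most $2/\kappa$. If this holds for $j+1$, the operator inverted in \eqref{flow} differs from $K\ge\kappa$ by at most
\[
\theta+\frac\kappa4+\frac{2\theta^2}\kappa\le\frac\kappa2 ,
\]
and the claim for $j$ follows.

Consequently $\varphi$ is analytic for $|z|<\kappa/4$, and $|\varphi|\le\theta+2\theta^2/\kappa\le2\theta$. Cauchy's estimate gives $|\varphi'|\le16\theta/\kappa\le1/2$ for $|z|\le\kappa/8$. So $\varphi$ is a contraction of this disc. Iterating from $0$, we reach in $C\log(2/\varepsilon)$ steps a point $z$ with
\[
|z|\le2\theta\le\Delta/16,\qquad|\varphi(z)-z|\le\varepsilon/4 .
\]

For this $z$, \eqref{vector} gives $\|\chi_j\|\le(2\theta/\kappa)^j\le n^{-j/4}$. By Lemma \ref{gauss}, $\|\pi\chi\|\ge1/2$. By Lemma \ref{formal},
\[
\|(H-e-\EB-z)\pi\chi\|\le\varepsilon/4+n^{-R/4}\le\varepsilon/2 .
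\]
Since $H$ is Hermitian, the left side does not increase when $z$ is replaced by $\re z$. We set $\lambda=e+\EB+\re z$.

The shells $0,\dots,R$ have total dimension at most $(nq)^{6R}\le(n/\varepsilon)^C$. Substituting $b=Uc+Vc^*$ writes $W$ as a polynomial in $c,c^*$ with at most $Cn^6$ coefficients. Its matrix in the occupation number basis of the $c_x$ is then explicit. The rest of the computation is linear algebra with matrices of this size.
\end{proof}

\begin{remark}[Rounding]\rm
The constructions use arithmetic, contractive iterations, inversion of matrices with inverse bounded by $M$, and diagonalization of Hermitian matrices. The last can be done in polynomial time with exponentially small backward error. Such an error amounts to a small change of $J$ or $v$, which Step 1 tolerates, or of $\cA$, which adds a small quadratic term to $W$. Errors are amplified by at most $n^{CR}\le(n/\varepsilon)^C$, so polynomially many bits suffice. The margins in \eqref{good} allow admissibility to be tested with finite precision. The running times therefore hold on a Turing machine.
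\end{remark}

\subsection{The main result}

The theorem has three parts. The first says that the gap implies Bogoliubov theory. The second is the algorithm. The third shows that finding the frame is the only hard step.

\begin{theorem}\label{main}
There is an absolute constant $\beta>0$ such that the following holds for every $q$. Let $H$ be as in Definition \ref{class}, with $\Delta\ge n^{-\beta}$ and $n\ge n_0(q)$.
\begin{enumerate}
\item In the natural frame, and for a suitable phase of $\Psi$,
\[
|E_0-e-\EB|+\|\Psi-\pi\chi_0\|\le Mn^{-1/2}.
\]
\item Let $e^{-n^\beta}\le\varepsilon\le1$. A deterministic classical algorithm, given $H$, $\Delta$ and $\varepsilon$, runs in time
\[
e^{C\Delta^{-9}}(n/\varepsilon)^C
\]
and returns a number $\lambda$, a frame, the matrices $U,V$, and the coefficients of a vector $\chi$ in the occupation number basis of the $c_x$. For a suitable phase of $\Psi$,
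\[
|\lambda-E_0|\le\varepsilon,\qquad\Big\|\frac{\pi\chi}{\|\pi\chi\|}-\Psi\Big\|\le\varepsilon .
\]
\item Given thresholds with $E_+-E_-\ge1/\mathrm{poly}(n)$, the promise problem of deciding whether $E_0\le E_-$ or $E_0\ge E_+$ is in $\mathsf{NP}$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Part 1.} By Proposition \ref{natural}, the natural frame is admissible, with $|f|\le Mn^{-1/2}$ and $\langle N\rangle\le M$. By \eqref{dyson} and Lemmas \ref{W} and \ref{gauss},
\[
\|(H-e-\EB)\pi\chi_0\|=\|\pi W\chi_0\|\le Mn^{-1/2},\qquad\|\pi\chi_0\|^2\ge1-M/n .
\]
So $H$ has an eigenvalue within $Mn^{-1/2}$ of $e+\EB$. Lemma \ref{lower} gives $e+\EB\le E_0+Mn^{-1/2}$. This eigenvalue is therefore below $E_0+\Delta$, and it equals $E_0$. By the gap, the component of $\pi\chi_0$ orthogonal to $\Psi$ has norm at most $Mn^{-1/2}$.

\emph{Part 2.} Put $\varepsilon'=\varepsilon\Delta/8$. Apply Proposition \ref{control} with precision $\varepsilon'$ to every admissible frame from Proposition \ref{search}. Each output satisfies $\lambda\ge E_0-\varepsilon'$.

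For a frame obeying \eqref{good}, Lemma \ref{lower} gives
\[
\lambda\le e+\EB+\Delta/16\le E_0+Mn^{-1/3}+\Delta/16\le E_0+\Delta/4 .
\]
An eigenvalue within $\varepsilon'$ of this $\lambda$ must be $E_0$. So this frame gives $\lambda\le E_0+\varepsilon'$, and the smallest output is within $\varepsilon'$ of $E_0$.

For the smallest output, the component of $\pi\chi/\|\pi\chi\|$ orthogonal to $\Psi$ has norm at most $\varepsilon'/(\Delta-\varepsilon')\le\varepsilon/4$. This gives the bound on the vector.

\emph{Part 3.} The witness is a frame. The verifier checks that it is admissible and runs Proposition \ref{control} with precision $\varepsilon'=\min\{\Delta/8,(E_+-E_-)/3\}$. It accepts if $\lambda\le(E_-+E_+)/2$. If $E_0\le E_-$, a frame obeying \eqref{good} is accepted, by the proof of Part 2. If $E_0\ge E_+$, every admissible frame gives $\lambda\ge E_+-\varepsilon'$ and is rejected.
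\end{proof}

\begin{corollary}\label{cor}
Fix $q$, and consider Hamiltonians as in Definition \ref{class}.
\begin{enumerate}
\item If $\Delta\ge(\log n)^{-1/9}$, in particular if $\Delta$ is constant, then $E_0$ and all two-site marginals of $\Psi$ can be computed with error $1/\mathrm{poly}(n)$ in polynomial time.
\item For $q=2$ and $\Delta=n^{-\beta'}$ with fixed $0<\beta'\le\beta$, the problem in Part 3 of Theorem \ref{main} is $\mathsf{NP}$-complete under randomized reductions.
\end{enumerate}
\end{corollary}

\begin{proof}
The first statement for $E_0$ is Part 2 of the theorem. For the marginals, let $O$ be a Hermitian two-site operator with $\|O\|\le1$, and let $0<t\le\min\{n^{-1/2},\Delta/4\}$. Then $(H+tO)/2$ satisfies Definition \ref{class} with gap $\Delta/4$.

A unit vector whose component orthogonal to $\Psi$ has norm $s$ has energy at least $E_0+t\langle O\rangle+\Delta s^2-2ts$ with respect to $H+tO$. Hence
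\[
E_0+t\langle O\rangle-t^2/\Delta\le\min\mathrm{spec}(H+tO)\le E_0+t\langle O\rangle .
\]
Two energy computations with inverse polynomial $t$ thus give $\langle O\rangle$. The second statement follows from Part 3 and Lemma \ref{hard}.
\end{proof}

\begin{remark}\rm
By rescaling, Part 3 also covers Hamiltonians with a constant gap on graphs of maximal degree $D\ge n^{1-\beta}$, with $\|h_i\|\le1$ and $\|h_{ij}\|\le1/D$. We have not optimized $\beta$ or the exponent $9$. Corollary \ref{cor} shows that the dependence on $1/\Delta$ cannot be polynomial unless $\mathsf{NP}\subset\mathsf{BPP}$. Interactions among three or more spins are not treated here.
\end{remark}

\section{Appendix}\label{appendix}

Throughout this section $\vartheta=|f|+n^{-1/2}$.

\begin{lemma}\label{W}
The operator $W$ is a sum of at most $C$ terms, each of which changes $N$ by a fixed amount of modulus at most two. On the sector $N=k$, a term of degree $g$ has norm at most $C|f|(k+2)^{g/2}$ if it contains $f$, and at most $Cn^{-1/2}(k+2)^{g/2}$ otherwise. Consequently
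\[
\|W\chi\|\le C\vartheta\|(N+1)^3\chi\|,\qquad|\langle\chi,W\chi\rangle|\le C\vartheta\langle\chi,(N+1)^3\chi\rangle .
\]
\end{lemma}

\begin{proof}
We suppress the level indices $a$, which take finitely many values. Let $X_i'$ be a product of $s\in\{1,2\}$ annihilation operators at site $i$. If $\chi$ and all $\phi_i$ have $k$ particles, then
\begin{equation}\label{elementary}
\sum_i\|X_i'\chi\|^2\le k^s\|\chi\|^2,\qquad\Big\|\sum_ib_i^*\phi_i\Big\|^2\le(k+1)\sum_i\|\phi_i\|^2 .
\end{equation}
The second bound is the adjoint of the first with $s=1$.

Let $Y_j$ be one of $b_j^*$, $b_j$, $b_j^*b_j$, $b_j^*b_jb_j$, and let $g'$ be its degree. For any coefficients $y$, on the sector $N=k$,
\begin{equation}\label{Y}
\Big\|\sum_jy_jY_j\Big\|\le|y|\,(k+1)^{g'/2}.
\end{equation}
This is standard for $g'=1$. In the other cases it follows from \eqref{elementary} and $\max_j|y_j|\le|y|$. It covers the terms containing $f$.

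By the substitution rules, every other term has the form
\[
\sum_ib_i^*X_i'\sum_{j\ne i}y_{ij}Y_j,\qquad|y_{ij}|\le C\|h_{ij}\| .
\]
The inner sum commutes with $X_i'$, and its coefficient vector has norm at most $Cn^{-1/2}$. Apply the second bound in \eqref{elementary}, then \eqref{Y}, then the first bound in \eqref{elementary}. This gives $Cn^{-1/2}(k+2)^{(1+g'+s)/2}$, as claimed. The final inequalities follow by summing over sectors, since $g\le6$.
\end{proof}

\begin{lemma}\label{gauss}
For an admissible frame the following hold.
\begin{enumerate}
\item If $\psi$ has at most $k$ quasi-particles, then $\|(N+1)^3\psi\|\le M(k+1)^3\|\psi\|$.
\item $\|\pi\chi_0\|^2\ge1-M/n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Substitute $b=Uc+Vc^*$ in $N$ and normal order. The number preserving part has a kernel of operator norm at most $M$. The pair terms have a kernel of Hilbert--Schmidt norm at most $\|U\|\|V\|_{HS}\le M$. The constant is $\|V\|^2_{HS}\le M$. Hence $\|(N+1)\psi\|\le M(k+1)\|\psi\|$, and $(N+1)\psi$ has at most $k+2$ quasi-particles. Three applications prove the first claim.

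For the second, write
\[
[\HB,b_x]=-(A^0b)_x-L_x,\qquad L_x=\sum_y(A^1_{xy}b_y+B_{xy}b_y^*).
\]
The operator $L_{ia}$ acts on sites other than $i$, and $\|L_{ia}\phi\|\le Cn^{-1/2}\|(N+1)^{1/2}\phi\|$. Let $A_i^0$ be the block of $A^0$ at site $i$. It is a diagonal block of $\cA$, so $A_i^0\ge\kappa$.

The vector $\psi^i=(b_{ia}b_{ia'}\chi_0)_{a,a'}$ in $\cF\otimes\mathbb C^{q-1}\otimes\mathbb C^{q-1}$ satisfies
\[
(K+A_i^0\otimes1+1\otimes A_i^0)\psi^i=-\big(L_{ia}b_{ia'}\chi_0+L_{ia'}b_{ia}\chi_0\big)_{a,a'} .
\]
The operator on the left is at least $2\kappa$. Therefore
\[
\sum_i\|\psi^i\|^2\le\frac C{\kappa^2n}\sum_x\|(N+1)^{1/2}b_x\chi_0\|^2=\frac C{\kappa^2n}\|N\chi_0\|^2\le\frac Mn .
\]
Finally, $\|\psi^i\|^2=\langle\chi_0,N_i(N_i-1)\chi_0\rangle$ and $1-\pi^*\pi\le\sum_iN_i(N_i-1)$.
\end{proof}

\begin{lemma}\label{lower}
If an admissible frame satisfies $\langle N\rangle\le M$, then $E_0\ge e+\EB-M\vartheta$.
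\end{lemma}

\begin{proof}
We first bound higher moments of $N$, using the short range of $H$ in the number of excited spins. Let $\Pi_k$ project onto $N=k$ in the spin space. Then $\Pi_lH\Pi_k=0$ for $|k-l|>2$.

By \eqref{dyson}, $H=\pi(e+\HB+W)\iota$. The terms that raise $N$ are the linear creation term, the pair creation term, and cubic terms. By Lemma \ref{W}, for $k<l\le n$,
\[
\|\Pi_lH\Pi_k\|\le C\big(|f|(k+2)^{1/2}+\|B\|_{HS}(k+2)+n^{-1/2}(k+2)^{3/2}\big)\le C(k+1).
\]
For a real function $\zeta$, the eigenvalue equation gives
\[
\langle\zeta(N)\Psi,(H-E_0)\zeta(N)\Psi\rangle=-\sum_{k<l}(\zeta(k)-\zeta(l))^2\re\langle\Pi_l\Psi,H\Pi_k\Psi\rangle .
\]
Take $\zeta(k)=(k+1)^p$ with $p=1,2$, and put $\mu_s=\langle(N+1)^s\rangle$. By \eqref{gap} and H\"older's inequality,
\[
\mu_{2p}\le\mu_p^2+C\Delta^{-1}\mu_{2p-1}\le\mu_p^2+C\Delta^{-1}\mu_{2p}^{1-1/(2p)} .
\]
Since $\mu_1\le M$, we obtain $\mu_2\le M$ and then $\mu_4\le M$. Now $\HB\ge\EB$ and Lemma \ref{W} give
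\[
E_0=\langle\iota\Psi,(e+\HB+W)\iota\Psi\rangle\ge e+\EB-C\vartheta\mu_3\ge e+\EB-M\vartheta .\qedhere
\]
\end{proof}

\begin{lemma}\label{hard}
For $q=2$ and every fixed $\beta'>0$, computing $E_0$ with error $1/4$, for Hamiltonians as in Definition \ref{class} with $\Delta=n^{-\beta'}$, is $\mathsf{NP}$-hard under randomized reductions. So is the corresponding decision problem.
\end{lemma}

\begin{proof}
We reduce from {\sc Max-Cut} on a graph with $k\ge 3$ vertices. For $s\in\{\pm1\}^k$ put
\[
\Gamma(s)=4k^3\sum_{\{u,v\}\text{ edge}}s_us_v+\sum_uw_us_u ,
\]
with $w_u$ independent and uniform in $\{1,\dots,k^2\}$. The second sum has modulus at most $k^3$. So $\min\Gamma$, known with error less than $k^3$, determines the maximum cut.

The isolation lemma \cite{MVV} states that, for independent uniform weights in $\{1,\dots,l\}$ on a set of $k$ elements, any nonempty family of subsets has a unique member of least weight with probability at least $1-k/l$. Hence $\Gamma$ has a unique minimizer $s^*$ with probability at least $1-1/k$. Assume that it does.

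Replace each vertex by $L$ qubits, so that $n=kL$. Let $\bar Z_u$ be the average of the Pauli matrices $Z$ in group $u$, and set
\[
H=\frac L{4k^4}\,\Gamma(\bar Z_1,\dots,\bar Z_k).
\]
Then $\|h_i\|\le1$ and $\|h_{ij}\|\le1/n$.

On a spin configuration, $\Gamma(\bar Z)$ is the mean of $\Gamma(s)$ when $s_u$ is read from a uniformly chosen qubit of group $u$, independently for each $u$. Unless every qubit agrees with $s^*$, we have $s\ne s^*$ with probability at least $1/L$. Since $\Gamma$ takes integer values, $H$ has a unique ground state, with
\[
E_0=\frac L{4k^4}\min\Gamma,
\]
and a gap of at least $1/(4k^4)$. For $L=(4k^4)^{\lceil1/\beta'\rceil}$ the gap is at least $n^{-\beta'}$, the prefactor is at least one, and $n$ is polynomial in $k$.
\end{proof}

\end{document}
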